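\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\U}{\mathcal U}
\newcommand{\JJ}{\mathfrak J}
\newcommand{\BB}{\mathfrak B}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\El}{El}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TR}{TR}
\DeclareMathOperator{\TC}{TC}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\title{Conjugacy of sofic shifts and algebraic K-theory}
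\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that topological conjugacy of two-sided sofic shifts is decidable, with no assumption of irreducibility or mixing. A sofic shift is presented by a matrix over the graded ring of a finite category. We show that an isomorphism of the cokernel modules comes from a conjugacy exactly when it preserves finitely many orientations and, for some matching of the short periodic orbits, finitely many torsion invariants vanish. The invariants lie in relative groups $K_1(\Lambda,t^N)$, where $\Lambda$ is a twisted polynomial ring over the integral group ring of a finite group. They combine the $NK_1$ obstruction of Boyle and Schmieding with an obstruction from $K_2(\Lambda/t^N)$. These groups need not be finitely generated; the test for vanishing rests on theorems of Geisser and Hesselholt on the cyclotomic trace.
\end{abstract}
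\maketitle
\tableofcontents

\section{Introduction}

Take a finite directed graph with a letter on each edge. The sequences of letters read along its bi-infinite paths, with the shift map, form a \emph{sofic shift}. When distinct edges carry distinct letters, this is a \emph{shift of finite type} (SFT). Two shifts are \emph{conjugate} if some homeomorphism between them commutes with the shift maps. Williams \cite{Wi} identified conjugacy of SFTs with strong shift equivalence of matrices over $\Z_+$. Nasu \cite{Na} did the same for sofic shifts, using symbolic matrices and the canonical cover of Krieger \cite{Kr}.

Neither theorem bounds the length of a strong shift equivalence. This leaves the classification problem (see \cite{Bo}): can conjugacy be decided? Kim and Roush decided the weaker relation of shift equivalence, for SFTs \cite{KR88} and for sofic shifts \cite{KR90}. They also showed that it does not imply conjugacy, even for mixing SFTs \cite{KR99}. A recent preprint \cite{Mix} decides conjugacy of mixing SFTs, and parametrizes the conjugacy classes in a shift equivalence class by a finite group.

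Sofic shifts bring a further difficulty. Finite groups $G$ act on fibres of the canonical cover, so group rings appear. Boyle and Schmieding \cite{BS} proved that a shift equivalence class over $\Z G$ splits into strong shift equivalence classes indexed by a quotient of $NK_1(\Z G)$, and this quotient can be infinite. Nevertheless we will prove the following.

\begin{theorem}\label{main}
There is an algorithm which, given two finite labelled graphs, decides whether the two-sided sofic shifts they present are conjugate.
\end{theorem}

The algorithm comes from a classification, Theorem \ref{classification}. The labels of a sofic shift generate a finite category, and the shift has a module over the ring of that category. Each recurrent $\mathcal J$-class $J$ of the category has a twisted polynomial ring $\Lambda_J$ over a finite group ring. Given a module isomorphism $\g@mma$ and a matching $\theta$ of short periodic orbits, we define in Section \ref{torsionsec} a torsion
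\[
\tau_{J,N}(\gamma,\theta)\in K_1(\Lambda_J,t^N).
\]
For $N$ large, $\gamma$ comes from a conjugacy if and only if it preserves the Perron orientations and all these torsions vanish for some $\theta$. We give no bound for $N$, and none for the running time of the algorithm.

Section \ref{decidesec} deduces Theorem \ref{main} from two later results. The first, Theorem \ref{step}, extends a conjugacy across one $\mathcal J$-class. Its main case takes Sections \ref{limitsec} and \ref{smallsec}. There we make presentations of the two shifts converge to a common limit, and then turn a path of real matrices into a chain of small integral moves. The second, Theorem \ref{word}, detects nonzero elements of $K_1(\Lambda_J,t^N)$.

\section{Background}\label{backsec}

In this section we set up labelled graphs, their isomorphisms and their modules, and we describe the earlier ideas that we use.

{\bf Graphs over a category.}
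Let $\D$ be a finite category with zero morphisms. We compose from left to right. Each nonzero morphism has a degree in $\Z/d$, and degrees add in nonzero products. A \emph{monomial} of \emph{length} $n\ge0$ is a symbol $ct^n$, with \emph{label} $c\neq0$ and $n\equiv\deg c$. The monomials are a basis of a ring $\Lambda$, in which $u=t^d$ is central. The \emph{order} of a sum is the least length of its terms. We write $t^N$ also for the ideal of elements of order at least $N$. Inequalities are coefficientwise, and $x^*=\sum_{k\ge0}x^k$.

A \emph{graph} is a finite directed graph with an object at each vertex and a monomial of positive length on each edge. Edges which acquire label zero are discarded. We identify a graph with its adjacency matrix $A$ and put $P_A=1-A$. The left module $M_A$ has a generator $e_i$ for each vertex, and relations $e=Ae$. It is the cokernel of $P_A$ on row vectors, and $u$ acts on it invertibly.

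A point of the shift $X_A$ is a bi-infinite path whose finite subpaths have nonzero labels, with integer times at its vertices which advance by the edge lengths. For vertex times $a\le a'$, let $x[a,a']$ be the label between them. Reducing modulo an ideal of $\D$ sets its elements to zero, and cuts $X_A$ down to a subsystem.

\begin{definition}
An \emph{isomorphism} $A\to B$ is a conjugacy $\phi\colon X_A\to X_B$ together with morphisms $T_x(a,b)$ and $T'_x(b,a')$. Here $a,a'$ are vertex times of $x$, $b$ is a vertex time of $\phi x$, and $b-a$, $a'-b$ are at least some fixed $k$. The morphisms run between the corresponding objects and have the elapsed time as degree. They are locally constant in $x$ and commute with the shift. Any two ways of composing labels, $T$ and $T'$ between the same two vertices are required to agree. We identify isomorphisms which agree after $k$ is increased.
\end{definition}

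The next lemma is a labelled form of Krieger's construction of the dimension module.

\begin{lemma}\label{module}
An isomorphism $\phi$ induces a module isomorphism $\gamma_\phi\colon M_A\to M_B$, compatibly with composition and reduction.
\end{lemma}

\begin{proof}
Call a finite sum of terms $ct^ne_i$ a \emph{start}. A \emph{ray} of a start is one of its terms together with an infinite path leaving $i$ at time $n$, such that the accumulated labels, beginning with $c$, are nonzero. By compactness, a subpath of given length which is far from both ends of a path with nonzero label occurs in $X_A$. So the local rules of $\phi$ and $T$ apply to rays after a bounded time. Say that two starts \emph{match} if there are a bijection between their rays and a time after which $\phi$ carries each ray to its partner, and $T$ does the same for accumulated labels.

Every start $y$ has a match. Take $1\ll q\ll q'\ll m$. Record for each ray its term, its path up to time $m+q$, and its image path from time $m-q'$ to the first vertex time $b\ge m+q'$. The record determines the vertex $j$ and the accumulated label $c'$ of the image at time $b$. Let $y'$ be the sum of $c't^be_j$ over distinct records. A ray of $y$ gives a ray of $y'$. Conversely a ray of $y'$, prolonged backwards by its record, can be decoded from time $m-q$ on. The result agrees with the record on $[m-q,m+q]$, so it defines a ray of $y$.

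Starts which match under the identity are equal in the module. Indeed, expand both by $e=Ae$ up to a late time. Terms without rays vanish by K\"onig's lemma, and the others have equal multiplicities. Matching respects sums, multiplication by monomials, composition and reduction. Since $e_i$ and $(Ae)_i$ have the same rays, $y\mapsto y'$ defines $\gamma_\phi$.
\end{proof}

This proof does not need $\D$ to be finite. Subdividing edges, splitting states and deleting vertices which no point visits are isomorphisms. So is a \emph{push}. To push an edge $x$ from $i$ to $j\ne i$ to the right, replace it by its products with the edges leaving $j$. This changes $P_A$ to $(1+x)P_A$ and fixes the generators of the module. A push to the left changes $P_A$ to $P_A(1+x)$ and induces right multiplication by $1+x$.

{\bf Sofic shifts.}
Let $X,X'$ be nonempty sofic shifts. The Krieger cover, which is computable, assigns to each letter $a$ a relation $m_a$ on its vertex set. A word occurs if and only if the product of its relations is nonempty. Choose $d$ so that, for each of the two shifts, an idempotent which is the product along a nonempty word is also the product along a word of length exactly $d$.

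Consider the category whose two objects $o,o'$ are the vertex sets, and whose nonzero morphisms are pairs (nonempty relation, degree). The shift $X$ is presented by the one-vertex graph $\sum_a(m_a,1)t$ at $o$, and $X'$ similarly at $o'$. We call these the \emph{standard graphs}. A \emph{context} is a subcategory with both objects and the zero morphisms, whose nonzero endomorphisms are exactly the labels of words, including the empty word. There are finitely many contexts.

\begin{lemma}\label{context}
$X$ and $X'$ are conjugate if and only if their standard graphs are isomorphic over some context.
\end{lemma}

\begin{proof}
By \cite{Na}, conjugacy implies strong shift equivalence of the symbolic matrices of the Krieger covers. Each step factors $\sum_a m_a$ as $RS$, where $R,S$ are formal sums of nonempty relations, and replaces it by $SR$. The bipartite code of this step is an isomorphism. Let $A,B$ be the standard graphs. The composite isomorphism has $T,T'$ generated by letters and by the terms of sums $R,S$ with $AR=RB$, $SA=BS$, $RS=A^l$ and $SR=B^l$. These equations show that the terms generate a context. The converse is immediate.
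\end{proof}

We enlarge a context to a category $\D$ with objects $(e,k)$, where $e$ is a nonzero idempotent and $k\in\Z/d$. A morphism $(e,k)\to(e',k')$ is a morphism $c=ece'$, with degree $\deg c+k'-k$. Now idempotents split, and edges can be subdivided into edges of length one.

{\bf $\mathcal J$-classes and covers.}
Fix a maximal chain of ideals of $\D$. Consecutive ideals $I\subset I\cup J$ differ by a $\mathcal J$-class $J$. When discussing $J$ we always reduce modulo $I$. By the Rees theory \cite{CP}, either $J\D J=0$, and $J$ is \emph{null}, or $J$ is \emph{regular}. In the regular case fix an object $\ep$ with $1_\ep\in J$. The nonzero endomorphisms of $\ep$ form a group $G$. A nonzero morphism out of $\ep$ has a right inverse, and dually. Each element of $J$ factors through $\ep$ as $\ell r$, uniquely up to $(\ell g,g^{-1}r)$.

Let $\Pi$ be the group $\{gt^n: g\in G,\ n\in\Z,\ n\equiv\deg g\}$. Its elements with $n\geq0$ span the twisted polynomial ring
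\[
\Lambda_J=\ep\Lambda\ep=\Z G_0[s],
\]
where $G_0$ is the degree zero subgroup and $s\in\Pi$ has least positive length.

Choose, for each object, representatives of degree zero for the nonzero morphisms into it from objects isomorphic to $\ep$, modulo isomorphisms of the source. The \emph{cover} $A^J$ has a vertex $(j,r)$ for each vertex $j$ and each representative $r$ into its object. An edge $ct^n$ from $j$ to $j'$ with $rc=gr'\ne0$ gives an edge $gt^n$ from $(j,r)$ to $(j',r')$. The labels of $A^J$ are invertible, and $\ep M_{A^J}=\ep M_A$. Isomorphisms lift to covers by $r\mapsto rT$, compatibly with this identification. There is a dual cover, built from morphisms into $\ep$.

Call a regular $J$ \emph{recurrent} if $\ep M_A\neq0$, that is, if $A^J$ has a cycle. Suppose this holds for a standard graph. Since every $\ell gr'\in\End(o)$ labels a word, the cover is strongly connected and its loops realize all of $G$. By the choice of $d$, they generate $\Pi$. Hence, for any isomorphic graph,
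\begin{equation}\label{irred}
\parbox{0.84\textwidth}{the bi-infinite paths of each cover lie in one strongly connected component, whose loops at a vertex with object $\ep$ generate $\Pi$.}
\end{equation}
Let $\lambda$ be the growth rate of the cover and put $\rho=1/\lambda$. Define $\chi\colon\Lambda_J\to\R$ by $\chi(gt^n)=\rho^n$. By Perron--Frobenius theory, the $\chi$-linear functionals on $\ep M_A$ form a line, oriented by nonnegativity on starts. An isomorphism $\gamma\colon M_A\to M_B$ preserves $\lambda$. It is \emph{positive at $J$} if it preserves this orientation, as every $\gamma_\phi$ does.

{\bf Antecedents.}
Semigroup rings entered the sofic problem in \cite{BK,KR90}, and the splitting of idempotents is used in \cite{CS}. Pushes are the moves of positive K-theory \cite{BW}. Wagoner found an obstruction in $K_2$ of a truncated polynomial ring \cite{Wag}. The $NK_1$ obstruction and the use of Fitting's theorem come from \cite{BS}. The loop splitting in Section \ref{limitsec} is modelled on \cite{BBG}. Lemma \ref{reservoir} combines the classical marker method with the nonoverlapping case of \cite{GJ}. We know \cite{Mix} only through its announced results. We do not use it, and we claim no priority for results or methods in the case of mixing SFTs.

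\section{The torsion of a module isomorphism}\label{torsionsec}

This section constructs our invariants. We start with a relative form of Fitting's theorem (compare \cite{BS}).

\begin{lemma}\label{fitting}
Let $A,B$ be graphs on the same vertices. Let $\mathfrak K$ be a nonunital ring spanned by matrices with a single monomial entry, containing $A-B$ and closed under multiplication by $A$ on both sides. Suppose $\gamma\colon M_A\to M_B$ and its inverse are given by $b,b'\in1+\mathfrak K$. Then
\[
E(P_A\oplus1)F=P_B\oplus1
\]
for units $E,F$ of $1+M_2(\mathfrak K)$, where $F$ induces $\gamma$ and is elementary relative to $\mathfrak K$.
\end{lemma}

\begin{proof}
Take
\[
F=\begin{pmatrix}1&b\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-b'&1\end{pmatrix}\begin{pmatrix}1&b\\0&1\end{pmatrix}\begin{pmatrix}0&-1\\1&0\end{pmatrix}
=\begin{pmatrix}2b-bb'b&bb'-1\\1-b'b&b'\end{pmatrix}.
\]
It induces $\gamma$, so it carries one row space onto the other. This gives an invertible $E$. Expanding $E=(P_B\oplus1)F^{-1}(A^*\oplus1)$ and its inverse as series shows that both lie in $1+M_2(\mathfrak K)$.
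\end{proof}

Replacing $b$ by $1+(b-1)B^n$ does not change $\gamma$. So if $A\equiv B$ mod $t^n$, we can take $E\equiv F\equiv1$ mod $t^n$.

Put $N^+=10(N+d)$. A \emph{matching at level $N$} is an isomorphism $\theta$ between the unions of the orbits of period less than $N^+$, each orbit being regarded as a cycle graph. There are finitely many, and they can be listed, since $T$ is eventually periodic on a periodic orbit. If $A\equiv B$ mod $t^{N^+}$, there is a tautological matching $\iota$. For a matrix $E$ over $\Lambda$, write $\ep E$ for the induced map of free $\Lambda_J$-modules.

\begin{theorem}\label{torsion}
For regular $J$, a module isomorphism $\gamma$ and a matching $\theta$ at level $N$ have a computable torsion $\tau_{J,N}(\gamma,\theta)\in K_1(\Lambda_J,t^N)$, with these properties.
\begin{enumerate}
\item It is additive under composition and compatible with lowering $N$.
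\item It vanishes if one isomorphism induces both $\gamma$ and $\theta$.
\item Suppose $A\equiv B$ mod $t^{N^+}$, and $\gamma$ is induced by a stable equivalence $EP_AF=P_B$ with $E\equiv F\equiv1$ mod $t^{N^+}$. Then $\tau_{J,N}(\gamma,\iota)=[\ep E]+[\ep F]$.
\end{enumerate}
\end{theorem}

\begin{proof}
We pass to the covers, so all labels are invertible. Put $n=N+d$. We work in the homotopy fibre $K(\Lambda,t^n)$ of $K(\Lambda)\to K(\Lambda/t^n)$, which $\ep$ maps to $K(\Lambda_J,t^N)$. The two-term complex $P_A$ is acyclic mod $t^n$. So it defines a point $[A]$ of this space, and module isomorphisms define paths.

Call $A$ \emph{separated} if its closed paths of length less than $N^+$ lie in disjoint simple cycles. Let $C$ be the union of these cycles. Let $\U_A$ be the integral path algebra of $A$, graded by length, and let $\U_C$ be that of $C$, with all vertices retained. Killing the other edges gives a retraction $\U_A\to\U_C$. We claim that
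\begin{equation}\label{retract}
K_i(\U_A,t^n)\cong K_i(\U_C,t^n),\qquad i=0,1 .
\end{equation}
For either algebra $K(\U,t)$ is contractible \cite{Wal}. Hence $K(\U,t^n)\simeq\Omega K(\U/t^n,t)\simeq\Omega\TC(\U/t^n,t)$ by \cite{DGM}. The cyclic bar construction of the truncated path category splits according to closed paths. A closed path not in $C$ has length at least $10n$, so it does not occur below simplicial degree $10$. This proves the claim. Consequently there is a unique homotopy class of paths $p_A$ from $[A]$ to $[C]$ over $\U_A$ which retracts to a constant path.

For separated $A,B$, define $\tau$ as the loop made of $\gamma$, $p_B$, the module map of $\theta^{-1}$, and $p_A^{-1}$. It is additive.

We prove (2) for separated graphs. First suppose that $B$ is labelled by paths in $A$, and that the isomorphism is defined over the path category of $A$. The loop then lifts to $\U_A$, and by \eqref{retract} we may test it in $\U_C$. There $A$ becomes $C$, and $B$ becomes its subgraph $B'$ lying over $C$. The only bi-infinite paths in $B'$ are its short cycles. Deleting the other edges is therefore an isomorphism over $\U_{B'}$. It retracts to the identity, so it represents $p_{B'}$, the image of $p_B$. Our loop is thus induced by isomorphisms whose composite is the identity, and it is trivial.

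This covers subdivision and passage to higher blocks. For a general $\phi$, subdivide to length one and take a high block graph of $\{(x,\phi x)\}$. Its two projections are of the kind just treated. Its two labellings differ by the degree zero isomorphisms $T_x(a,b)\,(\phi x)[a,b]^{-1}$ at the vertices. So they define naturally isomorphic functors on its path category, and the loop is again trivial.

For arbitrary graphs, define $\tau$ by passing to isomorphic separated graphs. By (2) the choice is immaterial. Applying (2) to the cycles which cease to be short gives compatibility with lowering $N$.

For (3), split the states of both graphs so that they remember the last $2N^+$ edges, with the memory erased by any edge of length at least $N^+$. The results are separated and congruent mod $t^{N^+}$, and the stable equivalences realizing the two splittings are congruent too. So assume $A,B$ separated. The points $[A]$ and $[B]$ are boundaries of the same loop in $K(\Lambda/t^n)$, which gives a path between them. It equals $p_Ap_B^{-1}$, by \eqref{retract} for the union of $A$ and $B$ along their short edges. The loop formed by this path and $\gamma$ is the relative torsion $[E]+[F]$, once its orientation is fixed.

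Finally, in a separated graph we can collapse each short cycle to a loop, and then push all other edges until they have length at least $N^+$. After changing base points and conjugating labels on the loops, and adding isolated vertices, the two graphs are congruent and $\theta=\iota$. Lemma \ref{fitting} and (3) then compute $\tau$.
\end{proof}

\section{Conjugacy is decidable}\label{decidesec}

Here we prove the classification and Theorem \ref{main}, taking for granted Theorems \ref{step} and \ref{word} below.

\begin{theorem}\label{classification}
Let $A,B$ be the standard graphs over a context. For all large $N$, a module isomorphism $\gamma\colon M_A\to M_B$ is induced by an isomorphism if and only if there is a matching $\theta$ at level $N$ such that
\begin{equation}\label{cond}
\gamma\text{ is positive at }J\text{ and }\tau_{J,N}(\gamma,\theta)=0\quad\text{for every recurrent }J.
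\end{equation}
The condition is necessary for every $N$.
\end{theorem}

\begin{proof}
Necessity is Theorem \ref{torsion}(2). For sufficiency, run through the chain of ideals from the zero ideal upwards. At each class take the level $N$ given by Theorem \ref{step}, using as $L$ the number $N^+$ of the preceding class. Then start from the empty isomorphism modulo $\D$, and apply Theorem \ref{step} in the reverse order.
\end{proof}

\begin{lemma}\label{arith}
One can decide whether $M_A\cong M_B$, and if so find an isomorphism. One can find a finite set which, for every $e\ge1$, generates $\Aut(M_A)$ modulo commutators and $e$th powers.
\end{lemma}

\begin{proof}
Put $a=u^{-1}$. The multiples of the generator of $M_A$ by monomials of length zero span a computable lattice $L$. It is stable under all $ct^n$ with $n\le0$, and $M_A=L[a^{-1}]$. Define $L'\subset M_B$ likewise, and put $\mathcal O=\End(L)$ and $H=\Hom(L,L')$, with respect to these operators. Then $\End(M_A)=\mathcal O[a^{-1}]$ and $\Hom(M_A,M_B)=H[a^{-1}]$.

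Let $\mathcal N$ be the nilpotent radical of $\mathcal O$. Then $\bar{\mathcal O}=\mathcal O/\mathcal N$ is an order in a semisimple algebra. Let $\bar H$ be $H/\mathcal NH$ modulo torsion. If $M_A\cong M_B$, then $\bar H[a^{-1}]$ is free of rank one over $\bar{\mathcal O}[a^{-1}]$, and every lift of a free generator is an isomorphism. Units lift modulo $\mathcal N$. Also $\mathcal N^j$ generates $\mathcal N^j[a^{-1}]$ modulo $e$. So the elements $1+x$, for $x$ in bases of the $\mathcal N^j$, account for $1+\mathcal N[a^{-1}]$.

It remains to test isomorphism, and find generators of automorphism groups, for modules $M=L_0[a^{-1}]$ with $L_0$ an $\bar{\mathcal O}$-lattice. Consider all lattices $L_1$ with $L_1[a^{-1}]=M$, and join $L_1$ to $L_2$ when $aL_1\subset L_2\subset L_1$. This graph is locally finite. It is connected, through the lattices $L_2+a^jL_1$. By the Jordan--Zassenhaus theorem it has finitely many $\Aut(M)$-orbits. The algorithms of Grunewald and Segal \cite{GS} solve the orbit problem for explicitly given arithmetic groups and find generators for them. So they test isomorphism of lattices and generate their automorphism groups. Explore neighbours until no new isomorphism class appears. The resulting list decides isomorphism with $M$. The stabilizers of the representatives, together with the identifications of their neighbours, generate $\Aut(M)$.
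\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A search through block codes finds a conjugacy if there is one. We describe a second search, which succeeds exactly when there is none.

By Lemma \ref{context} and Theorem \ref{classification}, nonconjugacy means that for some $N$, condition \eqref{cond} has no solution $\gamma$ for any of the finitely many contexts and matchings. Fix $N$, a context and $\theta$. By Lemma \ref{arith} we may assume that an isomorphism $\gamma_0$ has been found. Its signs and torsions form an element $w$ of
\[
\mathcal A=\prod_J\big(\Z/2\times K_1(\Lambda_J,t^N)\big).
\]
The signs and torsions of automorphisms, with the identity matching, form a subgroup $\mathcal A_0$. A solution exists if and only if $w\in\mathcal A_0$.

By Theorem \ref{word}(1), some multiple of $\mathcal A/\mathcal A_0$ is finitely generated. So $w\notin\mathcal A_0$ if and only if $w\notin\mathcal A_0+e\mathcal A$ for some $e\geq1$. By Lemma \ref{arith}, this says that finitely many explicit elements are nonzero in $\mathcal A/e\mathcal A$. Theorem \ref{word}(2) verifies such a statement whenever it is true.
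\end{proof}

\begin{corollary}
For finite groups $G$, equivariant conjugacy of $G$-extensions of SFTs is decidable.
\end{corollary}

\begin{proof}
This relation is strong shift equivalence over $\Z_+G$ \cite{BS2}. Use the edges as letters, and replace relations by triples (initial vertex, group element, terminal vertex), with identities adjoined. Lemma \ref{context} holds with the same proof, and nothing else depends on the nature of the labels.
\end{proof}

\section{Extension across a $\mathcal J$-class}\label{stepsec}

Our aim in this section and the next two is the following.

\begin{theorem}\label{step}
Fix $I\subset I\cup J$ and $L$. There is $N\geq L$ with the following property. Let $\gamma$ be a module isomorphism and $\theta$ a matching at level $N$ for the standard graphs modulo $I$. If $J$ is recurrent, assume that $\gamma$ is positive at $J$ and $\tau_{J,N}(\gamma,\theta)=0$. Suppose that modulo $I\cup J$ an isomorphism $\phi$ induces $\gamma$ and $\theta$. Then modulo $I$ there is an isomorphism which induces $\gamma$, and agrees with $\theta$ on orbits of period less than $L$.
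\end{theorem}

Write $Y$ for the subsystem obtained by reduction modulo $J$. If $J$ is regular but not recurrent, then reduction changes neither shifts nor modules, and there is nothing to prove. In the other cases we first make $\phi$ the identity. An \emph{$\ep$-vertex} is a vertex with object $\ep$.

\begin{lemma}\label{glue}
Let $\phi$ be an isomorphism between the reductions of graphs $A,B$ modulo $J$. Then $A,B$ are isomorphic to graphs $Z+S$ and $Z+S'$ in which $\phi$ becomes the identity. Here $Z$ has edges of length one with labels outside $J$, and $S,S'$ have labels in $J$. The bi-infinite paths of $Z$ can be confined to any neighbourhood of $Y$.

If $J$ is regular, all vertices outside $Z$ are $\ep$-vertices, and each edge of $S$ or $S'$ meets one. The $\ep$-vertices of $A$, and the edges between them, are retained.
\end{lemma}

\begin{proof}
Subdivide the edges with labels outside $J$ to length one. Let $\mathcal Z$ be the SFT of pairs of paths whose $q$-blocks occur in $\{(x,\phi x):x\in Y\}$. For large $q$ both projections of $\mathcal Z$ are injective, and $T,T'$ and their identities extend to $\mathcal Z$. The images are $q'$-step SFTs for some $q'$, which we take larger than $k$ and all coding ranges.

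In a path of $A$ or $B$, take the maximal subpaths of length at least $10q'$ which occur in the image of $\mathcal Z$. Trim $2q'$ from each end, and call what is left a \emph{run}. Along each run, record the decoded path in the other graph. For $B$, also relabel the run. Its first $k$ edges become one edge labelled $T'$, its last $k$ become one edge labelled $T$, and the others receive the labels from $A$. The product over the run is unchanged.

Now pass to a high block presentation, never looking past an $\ep$-vertex. In both graphs, the blocks inside runs form the same subgraph $Z$. By compactness there is $m$, independent of the block length, such that a path extending $m$ to each side of a position outside the runs has label in $J\cup\{0\}$. So every excursion from $Z$ has such a label, as does every long path outside $Z$. If $J$ is null, the excursions with nonzero label have bounded length, and we replace them by edges.

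Suppose $J$ is regular. At a vertex time $a$, look back along the shortest path of length at least $2m$, or to the last $\ep$-vertex if that is nearer. If the label of this path is zero, delete the vertex. If the path is not inside a run and has label $w_a\in J$, and the vertex is not an $\ep$-vertex, we \emph{cut} at $a$. Choose $\ell_a$ and $r_a\in\D w_a$ with $r_a\ell_a=1_\ep$ and $w_a\ell_ar_a=w_a$. Multiply the incoming label by $\ell_a$ and the outgoing label by $r_a$.

For cuts $a<b$, the morphism $r_ax[a,b]$ is a left multiple of $w_b$, so it absorbs $\ell_br_b$. Hence the new label between cuts is $r_ax[a,b]\ell_b$. Cutting is therefore an isomorphism: $T$ is a long old label followed by $\ell$, and $T'$ is a long new label followed by $r$ (with $\ell=r=1$ where there is no cut). Every excursion from $Z$ and every long path outside $Z$ now meets an $\ep$-vertex. Pushes remove the other vertices outside $Z$.
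\end{proof}

From now on $\gamma$ is the identity modulo $J$, so it is given by a matrix $1+g$ with the labels of $g$ in $J$.

\begin{center}{\bf The Null Case}\end{center}

Here there are no new periodic orbits. Since $J^2=0$, the matrix $1+g$ satisfies
\begin{equation}\label{nulleq}
S'=S-(1-Z)g+g'(1-Z)
\end{equation}
for some $g'$ with labels in $J$. A point contains at most one edge with label in $J$, so even a loop with such a label can be pushed.

Call $(i,c,j)$ \emph{stable} if $c\ne0$ and, for arbitrarily long paths of $Z$ leaving $i$ and entering $j$, with labels $c_1$ and $c_2$, we have $c\in c_1Jc_2$. Fix a word for each element of $J\cap\End(o)$ and of $J\cap\End(o')$. Take $Z$ so close to $Y$ that its bi-infinite paths avoid these words. We claim that, for every large length congruent to $\deg c$, a stable triple labels a path which uses an edge of $S$; likewise for $S'$.

By Ramsey's theorem the two long paths contain loops with idempotent labels $e,e'$. So we may assume that these loops are at $i,j$ and that $c=ece'$. The two periodic points correspond to points $y,y'$ of the standard graph, and we can write $e=T_1T_1'$ and $e'=T_2T_2'$ through $o$. Then $T_1'cT_2\in J$ labels one of our words $w$. Insert $w$ between the past of $y$ and the future of $y'$. Transferred back, this point joins the two loops with label $c$, and it leaves $Z$. We may assume $T_1'$ begins with the idempotent label of a stretch of $y$. Putting words of length $d$ with that label before $w$ gives all large lengths. This proves the claim.

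For a monomial $x$ with label in $J$, in a given matrix position, let $x[a]$ be $x$ placed so as to start at time $a$. Let $\mathbf G$ be the ordered group generated by these symbols, with relations $x[a]=(xZ)[a]=(Zx)[a-1]$. It is the direct limit of the free groups on the monomials spanning $[-m,m]$. So it has finite rank, is unperforated, and has Riesz interpolation. Put $\sigma x[a]=x[a+1]$. By \eqref{nulleq}, $S'[0]=S[0]-(1-\sigma)g[0]$.

Every element of $\mathbf G$ is, for large $l$, at most
\begin{equation}\label{dominate}
\sum_{-l\le i<0}S[i]+\sum_{0\le i<l}S'[i],
\end{equation}
and the same holds with $S,S'$ exchanged. To see this, let $v$ be the sum of the stable monomials spanning $[-m,m]$, with $m$ large. It is an order unit, and by the claim it is at most $\sum_{|i|\le m}S[i]$ and at most $\sum_{|i|\le m}S'[i]$. The values of a state on the $\sigma^iv$ form a positive two-sided linear recurrent sequence. Such a sequence cannot tend to zero in both directions. By compactness, \eqref{dominate} tends to infinity uniformly on states. An element which is strictly positive on all states is positive \cite{EHS}, so the assertion follows.

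Choose $l$ so that the sum $R$ of \eqref{dominate} and $g[0]$ is positive. With $S_0=S[-l]$ we have $S_0-(1-\sigma)R=S'[l]$. Put $U_j=\sum_{0\le i<j}\sigma^iS_0$. For $l\ll m\ll n$,
\[
U_n-R=\sum_{l\le i<m}S'[i]-g[m]+\sum_{m\le i<n-l}S[i]\ \ge0 .
\]
Put $R_n=R$, and choose by downward induction and interpolation
\[
0,\ \sigma^{-1}(R_{j+1}-S_0)\ \le\ R_j\ \le\ U_j,\ R_{j+1}.
\]
This is possible because the inequality $R_j\le S_0+\sigma R_j$ persists. Then $R_0=0$, and $y_j=R_{j+1}-R_j$ satisfies $0\le y_j\le S_0-(1-\sigma)R_j$.

Equalities and inequalities in $\mathbf G$ are realized by pushes. So we can pass from $S[-l]$ to $S'[l]$ by pushes, their inverses, and the replacements $y_j\mapsto\sigma y_j$, which do not change the graph. Let $1+g_1$ be the induced module map. Put $\kappa(x[a])=\sum_{0\le i<a}x[i]$, with the usual sign convention for $a<0$. A push to the right leaves $\kappa$ unchanged, a push of $x$ to the left subtracts $x[0]$, and a replacement adds $y_j$. The total change of $\kappa$ is \eqref{dominate}. Hence $g_1[0]=g[0]$ in $\mathbf G$. So the rows of $Z^k(g-g_1)$ are relations of the target module, for large $k$. Since $e=(Z+S)^ke$ in the source, $1+g_1$ induces $\gamma$. This finishes the null case.

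\begin{center}{\bf The Recurrent Case}\end{center}

An \emph{inlet} at a vertex $j$ of $Z$ is a class $Gr$ of nonzero morphisms from $\ep$, where $r$ is a left multiple of the labels of arbitrarily long paths of $Z$ ending at $j$. \emph{Outlets} $\ell G$ are defined dually. An $\ep$-vertex has one inlet and one outlet. Let $\JJ$ be spanned by the monomials $\ell rt^n$ in position $(i,j)$, with $\ell G$ an outlet at $i$ and $Gr$ an inlet at $j$. It is a nonunital ring, closed under multiplication by $Z$. For a radius $\mathsf r<1$, give $ct^n$ the norm $\mathsf r^n$, and let $\BB$ be the $\ell^1$ completion of $\JJ\otimes\R$. A subscript, as in $\JJ_n$ or $\BB_n$, means order at least $n$.

Take $Z$ close enough to $Y$ that some $\ep$-vertex $0$ is visited by a point. In block form, with the vertex $0$ last, write
\[
A=\begin{pmatrix}W&U\\V&a\end{pmatrix},\qquad f=a+VW^*U .
\]
Push the edges outside $Z$ through $Z$ until they lie in $\JJ$. Push $U$ to the left and $V$ to the right many times, and delete the $\ep$-vertices no longer visited. We then have:
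\begin{enumerate}
\item[(a)] for some $\mathsf r>\rho$, $A-Z\in\BB$, and $W$ has spectral radius less than one on $\BB$, acting on either side;
\item[(b)] $\chi(f)=1$, and the terms of $f$ generate $\Pi$;
\item[(c)] away from $0$, each outlet occurs in infinitely many terms of $W^*U$, and each inlet in infinitely many terms of $VW^*$.
\end{enumerate}
These follow from \eqref{irred}. For (a), which we need only when $\lambda>1$, the paths of a cover which avoid $0$ grow more slowly than $\lambda$. For (c), each inlet or outlet is joined to $0$ in its cover by arbitrarily long paths which otherwise avoid $0$.

For graphs $A,B\in Z+\JJ$ on the same vertices, $\gamma$ is also given by
\begin{equation}\label{tight}
1+(A^k-B^k)+A^kgB^k ,
\end{equation}
which lies in $1+\JJ_k$ for large $k$.

If $\lambda=1$, each cover has a single cycle. By (c), each graph consists of $Z$ and a separate loop $f$, the positive generator of $\Pi$. By \eqref{tight}, $\gamma$ is the sum of the identity and a unit of $\Lambda_J/(1-f)=\Z$. Positivity makes this unit $1$. The loop has no nontrivial automorphism, so $\theta$ is the identity too. Thus Theorem \ref{step} holds when $\lambda=1$, and from here on $\lambda>1$.

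\section{A common limit}\label{limitsec}

We now show that the two graphs have presentations converging to the same matrix of power series.

Let $\mathfrak A$ be the real $\ell^1$ completion of $\Lambda_J$ at radius $\mathsf r$. For $w\in\mathfrak A$, let $\bar w(t)$ be the scalar series obtained by sending $G$ to $1$. Let $e_0$ be the average over $G_0$, and put $z=1-e_0s/\chi(s)$. This element is central, and it divides exactly those $w$ with $\chi(w)=0$.

\begin{lemma}\label{perron}
Suppose $f\ge0$ has positive order, converges beyond $\rho$, and satisfies (b). For $\mathsf r>\rho$ close to $\rho$, $(1-f)/z$ is a unit of $\mathfrak A$. So the coefficient of $gt^n\in\Pi$ in $f^*$ is asymptotic to a positive constant times $\rho^{-n}$.
\end{lemma}

\begin{proof}
The algebra $\mathfrak A$ is finite over the series in $u$. So by Wiener's lemma we can test invertibility on irreducible representations, and $u=0$ causes no trouble. The others are unitary representations of $\Pi$, scaled by powers of some $t>0$. For $t\le\rho$, a vector fixed by $f$ forces $t=\rho$, and is fixed by every term of $f$, hence by $\Pi$. So the only singularity is $\chi$. It is simple because $\bar f{}'(\rho)>0$. Compactness extends this slightly beyond $\rho$.
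\end{proof}

A \emph{limit graph} is a matrix of power series with nonnegative integer coefficients and positive order, satisfying (a)--(c). Let
\[
\zeta(A)=\sum_{k\ge1}\tfrac1k\tr\big((A^J)^k\big),
\]
a formal sum of conjugacy classes of $\Pi$. It counts periodic points of the cover, so isomorphisms preserve it. It is also invariant under stable elementary equivalence. By the last paragraph of the proof of Theorem \ref{torsion}, vanishing torsion therefore gives the two graphs the same $\zeta$.

\begin{definition}
Let $\Sigma$ be a set of vertices containing an $\ep$-vertex, called the \emph{hub}. A \emph{reservoir} on $\Sigma$ at radius $\mathsf r$ consists of the following distinct edges. There is a finite sum $\beta$ of loops at the hub, generating $\Pi$, with $\bar\beta(\mathsf r)>1$. For each outlet in $\Sigma$ there is an edge $\alpha$ of that class into the hub. For each inlet in $\Sigma$ there is an edge $\omega$ of that class out of the hub.
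\end{definition}

\begin{proposition}\label{limit}
Let $\mathbf A,\mathbf B$ be limit graphs with the same $Z$ and $\zeta$. Let $\theta$ be a matching which is the identity on the orbits in $Z$. There are a radius $\mathsf r>\rho$, a limit graph $\mathbf C$, and procedures $\Phi_M,\Phi_M'$ which replace graphs near $\mathbf A$, respectively $\mathbf B$, by isomorphic graphs without changing $Z$, such that:
\begin{enumerate}
\item If $A_M\to\mathbf A$ and $B_M\to\mathbf B$ in norm, then $\Phi_MA_M\to\mathbf C$ and $\Phi'_MB_M\to\mathbf C$, and $\theta$ becomes $\iota$ for large $M$.
\item For a constant $c$, inputs congruent mod $t^n$ give outputs congruent mod $t^{n-c}$, by isomorphisms which agree on orbits of period less than $n-c$.
\item $\mathbf C$ has a reservoir on all its vertices, with hub $0$. Long monomials occur as loops at $0$ with multiplicity tending to infinity. Lemma \ref{perron} holds for $\mathbf C$ at radius $\mathsf r$.
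\end{enumerate}
\end{proposition}

\begin{proof}
We transform $\mathbf A$ and $\mathbf B$ into $\mathbf C$ by finitely many operations, decreasing $\mathsf r$ when necessary. The operations are these, and their mirror images:
\begin{itemize}
\item push a set $x$ of edges outside $Z$, either once or all the way through a set of vertices which contains neither $0$ nor their origins;
\item split an $\ep$-vertex, so that a set $x$ of its loops end at a new vertex, both vertices having copies of all outgoing edges;
\item conjugate an $\ep$-vertex by an element of $\Pi$, or subdivide a loop.
\end{itemize}
On a nearby finite graph we use the part of $x$ which is present, and stop repeated pushes after $M$ steps. This defines $\Phi_M$ and $\Phi'_M$. The repeated pushes converge geometrically by (a), uniformly in a neighbourhood. So (2) and the convergence in (1) hold, and we may work with limit graphs alone.

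\emph{Step 1: four constructions.}

\emph{Thinning.} We may discard any part of $U$, by pushing it to the left through $W$, and likewise any part of $V$. This preserves $W$ and $f$. First push the short edges, and then keep a bounded number of edges of each length. In this way we preserve (c) and give $VW^*U$ arbitrarily large order. If $W^*$ acts on monomials of $\JJ$ with coefficients $O(\mu^n)$, where $\mu>1$, we can make the coefficients of $VW^*U$ at most $\eta\mu^n$, for any $\eta>0$.

\emph{Extraction.} Let $0\ne x\le f$ and $x\ne f$. Suppose that $x$ is finite, or that every long monomial occurs in $f-x$ at least $c\mu^n$ times, with $c>0$ and $\mu$ as above. After thinning we have $x\le a$, and we split $0$ by $x$. This creates a vertex with loops $x$, and changes $1-f$ to $(1-x)^{-1}(1-f)$; that is, $f$ becomes $x^*(f-x)$. Conditions (a)--(c) persist, since $\chi(x)<1$. We extract one loop at the outset, so that $f$ is infinite.

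\emph{Fattening.} Extract a finite $\beta$ which generates $\Pi$ and has $\bar\beta(\mathsf r)>1$. Define $\mu>1/\mathsf r$ by $\bar\beta(1/\mu)=1$. By Lemma \ref{perron} for $\beta$, the new $W^*$ has coefficients $O(\mu^n)$, and every long monomial occurs in the new $f$ at least $c\mu^n$ times.

\emph{Supplying.} After fattening, keep one edge from $0$ to the new vertex, and push the others through it. For each old edge $v$ of $V$ and all long $\pi\in\Pi$, the new $V$ contains $\pi v$ many times. Push distinct copies along a fixed path to each old inlet. Then $V$ contains every long monomial at every old inlet, and later thinning can retain these. At the new vertex, any one long monomial can be produced by pushing the kept edge along the loops.

\emph{Step 2: triangular form.} Supply. Order the $\ep$-vertices other than $0$. Successively push through $Z$ and the earlier vertices all edges entering them from the next vertex. This preserves $V$, $W^*U$ and $f$, hence (c). Now $W$ is block triangular, with diagonal blocks $Z$ and scalar series $w_i$. Extraction preserves this form, and
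\begin{equation}\label{zetasum}
\zeta(\mathbf A)=\zeta(Z)+\textstyle\sum_i\zeta(w_i)+\zeta(f).
\end{equation}
We use primes for $\mathbf B$. Extracting single loops, we arrange that no orbit matched by $\theta$ passes through $0$.

We can also replace $w_i$ by $x$ and $x^*(w_i-x)$, for a single term $x\ne w_i$. To do so, split the vertex by $x$, and push once to the right the edges entering it from elsewhere. Then push the edge $x$ between the two halves through the new one. The first push ensures that (c) survives.

\emph{Step 3: making $f=f'$.} By Lemma \ref{perron}, $H=(1-\bar f')/(1-\bar f)$ has no zero or pole in $|t|\le\mathsf r$. So $H=\prod(1-t^n)^{k_n}$ with integers $k_n=O(\mathsf r^{-n})$. Separating the signs of the $k_n$, write $H=H_-/H_+$. The series $H_\pm$ have nonnegative coefficients and converge for $|t|<\mathsf r$.

Fatten both graphs, by $\beta$ and $\beta'$. For a scalar series $\psi$, let $\hat\psi=\sum\psi_n\,gt^n$, summed over $\Pi$. Then $w\hat\psi=(\bar w\psi)^\wedge$ for $w\in\mathfrak A$. With $m$ a large multiple of $d$, put
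\[
y=(t^m\bar\beta^*H_+)^\wedge,\qquad y'=(t^m\bar\beta'^*H_-)^\wedge .
\]
The coefficients of $y$ are $O(\mu^{n-m})$, and are eventually at least a constant times $\mu^{n-m}$. So $y\le f$, and $f-y$ can be extracted; the same holds for $f'-y'$. The extraction changes $f^*$ to $1+f^*y$. By construction $f^*y=f'^*y'$. So afterwards $f=f'$.

\emph{Step 4: matching the $w_i$.} By \eqref{zetasum}, $\sum\zeta(w_i)=\sum\zeta(w'_j)$. Keep the present $\mathsf r$ for the norms in this step. Fatten both graphs by one $\beta$, and leave that new vertex alone.

Repeatedly split a shortest term off each $w_i$ and $w'_j$. We obtain single loops of length less than $K$, and a bounded number of remainders of order at least $K$. The remainder of $w_i$ is at most $w_i^*$. So the total norm $\eta$ of the remainders tends to zero as $K\to\infty$.

By induction on length, $\zeta$ determines the number of single loops in each conjugacy class. So the single loops of the two graphs can be paired with conjugate ones, extending the pairing by $\theta$. An isomorphism between two single loops is conjugation by an element of $\Pi$. We can carry this out at their vertices, after lengthening the outgoing edges by pushes. So we may assume that the single loops agree, and that $\theta$ is the identity on them.

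Now let $w_i,w'_j$ denote the remainders. We find series $x_h\ge0$ of order at least $K$, for $h\in G$, with
\begin{equation}\label{comm}
\prod_j(1-w'_j)\prod_h(1-x_h)=\prod_i(1-w_i)\prod_h(1-h^{-1}x_hh).
\end{equation}
Suppose this holds below length $n$. The two sides have the same $\tr\log$, so their difference in length $n$ sums to zero on each conjugacy class. It is therefore a sum of terms $\pi-h^{-1}\pi h$, no more numerous than its own terms. Add these $\pi$ to the corresponding $x_h$. The total norm $b_n$ of the $x_h$ after this stage satisfies $b_n\le\eta+2(\eta+b_{n-1})^2$. So $b_n\le2\eta$ for all $n$, if $\eta$ is small.

All the series in \eqref{comm} have large order and coefficients at most $2\eta\mu^n$. So we can extract those on the left from $f$, in order, and those on the right from $f'$, omitting any which are zero. Afterwards we still have $f=f'$, and the nonzero diagonal series agree up to conjugation. Conjugate to make them equal.

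\emph{Step 5: the remaining edges.} Supply both graphs using the same $\beta$. Then apply the mirror image of this construction, again in the same way to both. The series $f$ and the diagonal blocks are now final. Fix $\mathsf r$ as in (a) and Lemma \ref{perron}.

Choose a long edge $\alpha$ for each outlet and a long edge $\omega$ for each inlet, with the same monomials in both graphs. At the two newest vertices, these come from the kept edges and from the copies of loops at $0$. Push the off-diagonal blocks of $W$ to the right, out of $W$. Then thin $U$ and $V$ to the chosen edges. A vertex without loops which occurs in only one graph is added to the other, by subdividing the loop $\omega\alpha$.

The two graphs now have the same $W,U,V$ and $f$, so they are equal. If the chosen edges are long enough, then $a=f-VW^*U$ contains any prescribed finite part of $f$, and has coefficients at least $c\mu^n/2$ in large lengths. This gives (3).
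\end{proof}

\section{Realizing small equivalences}\label{smallsec}

This section completes the proof of Theorem \ref{step}. A \emph{basic matrix} is $1\pm x$, with $x$ an off-diagonal monomial of $\JJ$; its length is that of $x$. We first give a meaning to matrices with a few negative terms.

\begin{lemma}\label{reservoir}
Let a graph or limit graph $\mathbf A$ have a reservoir on $\Sigma$. For $n_0$ large, depending only on the reservoir, the following holds. Consider polynomial matrices $A$ such that $A-\mathbf A\in\BB_{n_0}$ is supported on $\Sigma\times\Sigma$ and has norm at most $1/4$. Each determines a graph $\mathcal X(A)$, with a map from the cokernel of $P_A$ to its module. If $A$ is a graph, then $\mathcal X(A)=A$.

If $P_A$ and $P_{A'}$ differ by a basic matrix on $\Sigma$ of length at least $n_0$, on either side, then an isomorphism $\mathcal X(A)\to\mathcal X(A')$ induces the corresponding map of cokernels. It is the identity on orbits of period less than $n_0$.
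\end{lemma}

\begin{proof}
Consider the paths $\alpha b\omega$, with $b$ a word in the loops $\beta$. Two occurrences of such paths cannot overlap. By Lemma \ref{perron}, every monomial of $\JJ$ on $\Sigma\times\Sigma$ of length $n\ge n_0$ is the monomial of at least $\mathsf r^{-n}$ of them.

Write $A=A_+-A_-$, where the graph $A_+$ contains $Z$ and the reservoir, and $A_-\ge0$ is supported on $\Sigma\times\Sigma$, with order at least $n_0$ and norm at most one. In $A_+$, forbid a set of the paths $\alpha b\omega$ whose monomials sum to $A_-$. Let $\mathcal X(A)$ be the graph which remembers proper prefixes of forbidden paths. Send $e_i$ to the vertex $i$ with empty memory. The relation $e+A_-e=A_+e$ holds because the two sides have the same rays.

The choices do not matter. Different forbidden sets are exchanged by permuting nonoverlapping paths with equal monomials. Adding an edge to $A_+$, and forbidding one more path with that monomial, amounts to writing the edge in place of the path. These isomorphisms fix the $e_i$.

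Now let $P_{A'}=(1+x)P_A$. Add $x$ to both $A_+$ and $A_-$, and push this new edge to the right. The forbidden paths become the old ones, together with $(x\alpha)b\omega$ for each forbidden $\alpha b\omega$ which can follow $x$. They still overlap neither each other nor the reservoir paths. Their total norm is at most one, if we start with $\|A_-\|\le1/4$ and $\|x\|\le1/4$. Exchange the new ones for unused reservoir paths. The result is $\mathcal X(A-x+xA)$, and the $e_i$ are fixed. A push to the left works in the same way and induces $1+x$. For $1-x$, take the inverse. None of the altered paths occurs in an orbit of period less than $n_0$.
\end{proof}

Fix a set $\Sigma$ of vertices with at least three $\ep$-vertices, and a spare $\ep$-vertex outside it. Let $\Gamma_n$ be generated by the basic matrices on $\Sigma$ of length at least $n$. Define a trace on $\BB$ by sending a diagonal monomial $\ell rt^m$ to the conjugacy class of $r\ell t^m$, or to zero if $r\ell=0$. Let $\G_n$ be the group of units $g\in1+\BB_n$ on $\Sigma$ with $\tr\log g=0$ as a formal series. It contains $\Gamma_n$, and it is contractible, by scaling $t$ to zero.

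\begin{lemma}\label{track}
Given $\eta>0$ and $n_0$, the following hold for all large $n$.
\begin{enumerate}
\item For $g\in\G_n$ there is $h\in\Gamma_{n/3}\cap\G_n$ with $\|gh^{-1}-1\|<\eta$.
\item Let $g_v$, $0\le v\le1$, be a path in $\G_n$ from $1$ to $g\in\Gamma_n$. Then $g$ is reached from $1$ by left multiplications by basic matrices of length at least $n_0$, possibly using the spare vertex. As $v$ increases from $0$ to $1$, the successive partial products $h$ satisfy $\|hg_v^{-1}-1\|<\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\delta$ small, and $n$ with $\mathsf r^{n/7}\le\delta^2$. Implied constants depend only on $\Sigma$, $\D$ and $\mathsf r$. In length $m\ge n$, the elements of trace zero are spanned by off-diagonal monomials and by differences $xy-yx$, with $x,y$ off-diagonal monomials of length at least $m/3$. Indeed, these differences move a diagonal monomial to any other $\ep$-vertex, and conjugate it by $\Pi$. The commutator $[1+x,1+y]$ equals $1+xy-yx$ up to terms of length at least $4m/3$.

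We round a path $g_v$ as follows. Suppose $g_vh^{-1}=1+w$, with $h\in\G_n$ and $\|w\|\le\delta$. Then $\|\tr w\|=O(\delta^2)$. Round the coefficients of $w$ with respect to the spanning elements, and truncate. The error is $O(\delta^2+\mathsf r^n)$. Multiplying $h$ by the corresponding basic matrices and commutators reduces $\|w\|$ to $O(\delta^2)$, through values $O(\delta)$. Now advance $v$ and repeat. We obtain a word which stays $O(\delta)$-close to the path. This proves (1).

For (2) we must also reach $g$ exactly. Call an element \emph{short} if it is a product of permitted basic matrices, with all partial products $1+O(\delta)$. Suppose $c=1+O(\delta)$ lies in $\Gamma_{n/3}$, and $1+x$ is basic of length at least $n/3$. Factor $x=x_1x_2$ through the spare vertex, in nearly equal lengths. Since $x_2x_1=0$,
\[
c(1+x)c^{-1}=[\,1+cx_1,\ 1+x_2c^{-1}\,],
\]
so this conjugate is short.

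Consider two words whose partial products $h,h'$ stay $O(\delta)$-close. The quotient $c=h'h^{-1}$ changes by left and right multiplications by basic matrices. A right multiplication is a left multiplication by a conjugate as above. Since $c$ stays $1+O(\delta)$, its final value is short, with a constant independent of the lengths of the words.

Write $g$ as a word in $\Gamma_n$, and interpolate linearly to get a path. By contractibility there is a finite sequence of paths from $1$ to $g$, beginning with this one and ending with $g_v$, in which neighbours are $\delta$-close. Round each of them, using the word itself for the first. The endpoints $g=h_0,h_1,\dots,h_l$ are all $O(\delta)$-close to $g$, and each $h_ih_{i+1}^{-1}$ is short. Follow the last word to $h_l$, and then pass through $h_{l-1},\dots,h_0$.
\end{proof}

We use two classical facts \cite{Ba,V69,V81}. For $k\geq3$ and an ideal $\mathfrak a$ of any ring, $\El_k(\,\cdot\,,\mathfrak a^2)$ lies in the group generated by elementary matrices with entries in $\mathfrak a$. Since $\Lambda_J$ is finite over $\Z[u]$, it has stable rank at most three, so $K_1(\Lambda_J,\mathfrak a)=\GL_k(\Lambda_J,\mathfrak a)/\El_k(\Lambda_J,\mathfrak a)$ for $k\ge4$. Thus, on $k\ge4$ $\ep$-vertices,
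\begin{equation}\label{stable}
\ker\big(\GL_k(\Lambda_J,t^{2n+2d})\to K_1(\Lambda_J,t^{2n+2d})\big)\subset\Gamma_n .
\end{equation}

\begin{proposition}\label{local}
Let $\mathbf C$ be as in Proposition \ref{limit}. Let $C_M,C'_M\to\mathbf C$ be graphs whose covers have growth rate $\lambda$. Let $\gamma_M$ be isomorphisms between their modules, positive at $J$ and equal to the identity modulo $J$. Suppose $\tau_{J,m_M}(\gamma_M,\iota)=0$, with $m_M\to\infty$. Then, for large $M$, $\gamma_M$ is induced by an isomorphism which is $\iota$ on orbits of period less than $L$.
\end{proposition}

\begin{proof}
\emph{Stabilization.} Adjoin identity blocks to $P_{\mathbf C}$: a second copy of the vertices, a fixed large number of $\ep$-vertices, and a spare one. Allow all inlets and outlets at the new vertices. Lemma \ref{reservoir} remains true near $P_{\mathbf C}\oplus1$, with a smaller neighbourhood and a larger $n_0$. Indeed, for long edges $\alpha,\omega$ at the new vertices,
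\[
(1-\omega)(P_{\mathbf C}\oplus1)(1-\alpha)=\begin{pmatrix}P_{\mathbf C}+\omega\alpha&-\omega\\-\alpha&1\end{pmatrix}
\]
presents a nonnegative matrix with a reservoir on all vertices. For a nearby graph this change is undone by pushes. Conjugation by a fixed basic matrix turns a long basic matrix into a bounded product of long ones. (If their positions are opposite, first write the long one as a commutator through a third vertex.)

Choose $\eta$ small for this neighbourhood, take $n_0\ge L$, and fix $n$ from Lemma \ref{track}. Only then take $M$ large. Write $P,P'$ for the stabilized matrices of $C_M,C'_M$, without the spare vertex.

\emph{An elementary equivalence.} By \eqref{tight} and Lemma \ref{fitting}, $\gamma_M$ is induced by $EPF=P'$. Here $E,F\in1+\JJ$ act on the first two copies of the vertices, and are congruent to $1$ to an order tending to infinity. By Theorem \ref{torsion}(3), the classes of $\ep E$ and $\ep F$ both vanish at a level tending to infinity.

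Factor $E=1+XY$ through the extra $\ep$-vertices, with $X,Y$ of large order. Then
\[
\begin{pmatrix}1&0\\-YE^{-1}&1\end{pmatrix}\begin{pmatrix}1&X\\0&1\end{pmatrix}\begin{pmatrix}1&0\\Y&1\end{pmatrix}\begin{pmatrix}1&-E^{-1}X\\0&1\end{pmatrix}=\begin{pmatrix}E&0\\0&(1+YX)^{-1}\end{pmatrix}.
\]
So $1+YX$ is trivial in relative $K_1(\Lambda_J)$ at a large level, and \eqref{stable} gives $E\in\Gamma_n$. In the same way $F\in\Gamma_n$.

By Lemmas \ref{reservoir} and \ref{track}, and the mirror image of the latter, it now suffices to find paths $E_v,F_v$ in $\G_n$ from $1$ to $E,F$, along which $E_vPF_v$ stays near $P$.

\emph{Division by $P$.} In the block notation at $0$,
\[
P^{-1}=(W^*\oplus0)+\xi f^*\nu,\qquad \xi=\binom{W^*U}{1},\quad \nu=(VW^*\ \ 1).
\]
Column $0$ of $\BB$ is a free $\mathfrak A$-module on the outlets. Applying $\chi$ gives a finite dimensional space $\mathcal L$, on which the kernel of $P$ is spanned by the image $\bar\xi$ of $\xi$. By Lemma \ref{perron}, if $y\in\BB$ and $y\bar\xi=0$, then $yP^{-1}\in\BB$. Moreover $\|yP^{-1}\|=O(\|y\|)$, uniformly for large $M$, because $(1-f)/z$ converges to a unit.

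The equation $EPF=P'$ gives $F\bar\xi'=c\bar\xi$. The positive functional on $\ep M_{C_M}$ is $y\mapsto\chi(y\xi)$, so positivity of $\gamma_M$ says that $c>0$.

\emph{The stabilizer is connected.} Row $0$ of $\BB$ gives linear functionals on $\mathcal L$. Let $\mathcal L^\circ$ be the complement of their common kernel. That kernel has codimension at least three, because of the $\ep$-vertices. So $\mathcal L^\circ/\R_{>0}$ is simply connected.

For $x\in\mathcal L^\circ$, every vector has the form $yx$ with $y\in\BB_n$ of trace zero. Indeed, take a column times a row, and correct the trace using a row on the $\ep$-vertices which kills $x$. By exponentiation and the inverse function theorem, the orbit maps of $\G_n$ have local sections. So $\G_n$ is a fibre bundle over $\mathcal L^\circ/\R_{>0}$. As $\G_n$ is contractible, the stabilizer of the ray of $\bar\xi$ is path connected.

\emph{The paths.} Since $\bar\xi$ and $\bar\xi'$ have the same limit, local sections give $F_0\in\G_n$ with $F_0\bar\xi'=\bar\xi$, and $F_0\to1$ as $M\to\infty$. By division,
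\[
E_0=P'F_0^{-1}P^{-1}=1+(P'F_0^{-1}-P)P^{-1}
\]
lies in $1+\BB_n$ and tends to $1$. It lies in $\G_n$, since $E_0=E\cdot PFF_0^{-1}P^{-1}$.

Join $1$ to $FF_0^{-1}$ by a path $F_v$ in the stabilizer of the ray. By division again, $E_v=PF_v^{-1}P^{-1}$ is a path in $\G_n$. It ends at $E_0^{-1}E$, and $E_vPF_v=P$ throughout. Finally, multiply on the left and right by the small paths from $1$ to $E_0$ and $F_0$ obtained by scaling $t$.
\end{proof}

Proposition \ref{local} needs torsion to vanish at levels tending to infinity, whereas Theorem \ref{step} assumes this at one level. We close the gap with a reservoir fixed in advance.

\begin{proof}[End of the proof of Theorem \ref{step}]
\emph{Choice of $N$.} Apply Lemma \ref{glue} to the identity of the first standard graph, and extract loops. We get $\ep$-vertices $0$ and $0'$, both visited by points. At $0'$ there are loops $\beta$, at least two of them, generating $\Pi$, and seven further loops of length at least $2d$. Subdividing five of those at new $\ep$-vertices would give a reservoir with hub $0'$ on these six vertices, at some radius $\mathsf r_0<1$. Take $n_0\ge L$ from Lemma \ref{reservoir}. Take $n_1\geq n_0$ from Lemma \ref{track}, with $\eta=1/10$, for four of the new vertices, the fifth being spare. Put $N=2n_1+2d$.

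\emph{Approximation.} Given $\gamma,\theta,\phi$, apply Lemma \ref{glue} to this graph and the second standard graph. Take $Z$ so close to $Y$ that its orbits of period less than $N^+$ lie in $Y$. Arrange (a)--(c). The loops at $0'$ survive, and we now subdivide the five. Call the resulting graphs $A$ and $B$.

Let $A_K$ come from $A$ by pushing the five edges $\alpha$ to the right $K$ times along the loops $\beta$. These graphs converge to a limit graph $\mathbf A$. Apply Proposition \ref{limit} to $\mathbf A$ and $B$; by (a), its radius is less than $\mathsf r_0$. Choose $n_M\le M$, tending to infinity, with $\Phi_MA_M\equiv\Phi'_MB$ mod $t^{n_M^+}$. Transport $\gamma$ to these graphs, and let $\kappa_M$ be its torsion with $\iota$ at level $n_M$. At level $N$ it becomes $\tau_{J,N}(\gamma,\theta)=0$.

\emph{Removing $\kappa_M$.} Represent $\kappa_M$ in $\GL_4(\Lambda_J,t^{n_M})$, on the four vertices. By \eqref{stable} the representative lies in $\Gamma_{n_1}$, and hence in $\G_{n_M}$. Correct it by Lemma \ref{track}(1). We get $\Theta_M\in\Gamma_{n_1}\cap\G_{n_M}$, tending to $1$ at radius $\mathsf r_0$, whose class is $\kappa_M$ at level $\lfloor n_M/3\rfloor$.

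Apply Lemma \ref{track}(2) to the path obtained by scaling $t$ in $\Theta_M$. With Lemma \ref{reservoir}, this gives an isomorphism from $A$ to $\mathcal X(1-\Theta_MP_A)$. It fixes the generators, and the orbits of period less than $L$. The forbidden paths start with the edges $\alpha$ at the four vertices. After $K\ge M$ pushes along $\beta$, with $K$ large, they become single edges, which we delete. So $A$ is isomorphic to the graph
\[
\tilde A_M=A_K-(\Theta_M-1)P_A .
\]
We have $\tilde A_M\to\mathbf A$ and $\tilde A_M\equiv A_M$ mod $t^{n_M}$. By Theorem \ref{torsion}(3), the induced map from the module of $A_M$ to that of $\tilde A_M$, with $\iota$, has torsion $[\Theta_M]$ at a level tending to infinity. By Proposition \ref{limit}(2) and Theorem \ref{torsion}(2), this remains true after $\Phi_M$ is applied.

By additivity, $\gamma$ transported to $\Phi_M\tilde A_M$ and $\Phi'_MB$ has zero torsion with $\iota$, at a level tending to infinity. Proposition \ref{local} realizes it. The composite isomorphism agrees with $\theta$ on orbits of period less than $L$.
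\end{proof}

\section{Detecting elements of $K_1(\Lambda_J,t^N)$}\label{wordsec}

It remains to prove the following. In this section $R=\Z G_0$, and $\Lambda$ denotes the twisted polynomial ring $\Lambda_J=R[s]$.

\begin{theorem}\label{word}
Let $\mathcal K=K_1(\Lambda,t^N)$.
\begin{enumerate}
\item For some $e\ge1$, the group $e\mathcal K$ is finitely generated.
\item There is a procedure which, given $\Lambda$, $N$, $e$ and a matrix in $\GL(\Lambda,t^N)$, halts exactly when the class of the matrix in $\mathcal K/e\mathcal K$ is nonzero.
\end{enumerate}
\end{theorem}

\begin{proof}
For an order in $\mathbb QG_0$, let $\mathfrak r$ be the preimage of its radical modulo $|G_0|$. Starting from $R$, repeatedly replace the order by the left order of $\mathfrak r$. This ends with a hereditary order $H$ with $\mathfrak r_R\subset\mathfrak r_H$ \cite[\S39]{Re}. The construction is canonical, so $s$ normalizes $H$. Let $\bar R,\bar H$ be the finite semisimple quotients. We have a square
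\begin{equation}\label{square}
\begin{matrix}R[s]&\longrightarrow&H[s]\\ \downarrow&&\downarrow\\ \bar R[s]&\longrightarrow&\bar H[s].\end{matrix}
\end{equation}
The rings $H,\bar R,\bar H$ are regular Noetherian, so $K(\,\cdot\,,t)$ is contractible at those three corners \cite{Wal}. For large $j$, $\mathfrak a=|G_0|^jH[s]$ is a common ideal of the top rings, and the bottom rings are quotients of $R[s]/\mathfrak a$ and $H[s]/\mathfrak a$ by nilpotent ideals.

(1) The groups with a finitely generated multiple form a Serre class. The relative $K$-groups of a nilpotent ideal in a ring of nonzero characteristic have bounded exponent \cite{GH3}. So the class contains $K_1(\Lambda/\mathfrak a^2)$ and $K_2(H[s]/\mathfrak a^2)$. It also contains $K_1(H[s])=K_1(H)$, and hence $K_1(H[s],\mathfrak a^2)$. The map $K_1(\Lambda,\mathfrak a^2)\to K_1(\Lambda)$ factors through that group, because $\El(H[s],\mathfrak a^2)\subset\El(\Lambda)$. So the class contains $K_1(\Lambda)$. Finally, $K_2(\Lambda/t^N)$ is finitely generated, by homological stability and the finiteness properties of arithmetic groups. This proves (1).

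(2) We may assume $e=p^k$. For a functor $\mathcal E$ from rings to spectra, take the total fibre of $\mathcal E(\,\cdot\,,t)$ on \eqref{square}. Let $\Psi\mathcal E$ be the fibre of its map to $\mathcal E(\Lambda/t^N,t)$, reduced modulo $p^k$. Then $\Psi K\simeq K(\Lambda,t^N)/p^k$, so $\mathcal K/p^k\mathcal K$ embeds in $\pi_1\Psi K$.

Geisser and Hesselholt proved that, with coefficients $\Z/p^k$, the trace $K\to\{\TC^n\}_n$ is a pro-isomorphism on birelative groups \cite{GH1} and on the relative groups of nilpotent ideals \cite{GH2}. The functor $\Psi$ is built from these by extensions. So an element of $\pi_1\Psi K$ is nonzero if and only if its image in some $\pi_1\Psi\TC^n$ is nonzero. For fixed $n$, we show that this can be decided.

\emph{Weights.} We use the notation of \cite{HM}, with $\mathsf R$ for restriction and $\mathsf F$ for Frobenius. Thus $\TC^n$ is the fibre of $\mathsf R-\mathsf F\colon\TR^n\to\TR^{n-1}$. The grading by length splits $\Psi\TR^n$ as a sum of spectra $T^n(m)$, $m\ge1$. The map $\mathsf F$ preserves $m$. The map $\mathsf R$ sends weight $pm$ to weight $m$, and kills the weights prime to $p$.

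The Teichm\"uller element $[u]\in\pi_0\TR^n(\Z[u])$ has weight $dp^{n-1}$. It satisfies $\mathsf R([u]y)=[u]\mathsf Ry$ and $\mathsf F([u]y)=[u]^p\mathsf Fy$. For $q\le2$ and $m\ge m_0=10Np^n$,
\begin{equation}\label{period}
[u]\colon\pi_qT^n(m)\to\pi_qT^n(m+dp^{n-1})\quad\text{is bijective.}
\end{equation}
Indeed, the contribution of $\Lambda/t^N$ is $4$-connected in these weights, as in the proof of \eqref{retract}. For a corner $Q[s]$ of the square, the two-term bimodule resolution expresses the part of $\THH$ containing $s^i$, $i\ge1$, as the cofibre of one minus conjugation by $s$ on $\THH(Q;Qs^i)$. The same description holds for $Q[s^{\pm1}]$. So in positive weights the two rings have the same $\THH$, and hence the same $\TR^n$, by the cofibration sequence
\begin{equation}\label{fund}
\THH_{hC_{p^{n-1}}}\to\TR^n\to\TR^{n-1}.
\end{equation}
For $Q[s^{\pm1}]$, the element $[u]$ is invertible. This proves \eqref{period}.

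\emph{Effectiveness.} The spectra and maps above are given by explicit simplicial constructions \cite{DGM,HM}; we use $\mathrm{Ex}^\infty$ for fibrant replacement. So representatives of homotopy classes, and homotopies between them, can be enumerated. Induced maps can be evaluated, and a preimage can be found by search when one exists.

Call such a homotopy group \emph{known} if we have a finite list with one representative of each element. If the four outer groups in a five-term exact sequence are known, then so is the middle one. The skeleta of $\THH$ in a fixed weight are built from finitely many smash products of Eilenberg--Mac\,Lane spectra of explicit finitely generated groups. Their homotopy groups modulo $p^k$ are known, by effective homology \cite{RS}. The skeleta of homotopy orbits, and \eqref{fund}, now show that every $\pi_qT^n(m)$ is known.

\emph{The decision.} Let $x\in\pi_1\Psi\TC^n$. Its image in $\pi_1\Psi\TR^n$ lies in a finite sum of known groups, where we test it. If the image is zero, find $w\in\pi_2\Psi\TR^{n-1}$ with boundary $x$. Then $x=0$ if and only if
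\begin{equation}\label{system}
\mathsf Ry_{pm}-\mathsf Fy_m=w_m\qquad(m\ge1)
\end{equation}
has a solution $y_m\in\pi_2T^n(m)$ with finite support.

Put $D^0_m=0$ and $D^{i+1}_m=\mathsf F^{-1}(\mathsf RD^i_{pm})$. The union $D_m$ of these increasing subgroups consists of the $y_m$ which extend to a finitely supported solution of the homogeneous equations at $m,pm,p^2m,\dots$. By \eqref{period} and induction, $D^i_{m+dp^{n-1}}=[u]D^i_m$ for $m\ge m_0$. So the recursion involves only finitely many finite groups, and we can run it until it stabilizes. This computes $D_m$ for $m\ge m_0$.

Choose $m_1\ge m_0$ beyond the support of $w$. Then \eqref{system} has a finitely supported solution if and only if its equations for $m<m_1$ have a solution in which $y_m\in D_m$ for the indices $m\ge m_1$ that occur. This is a finite problem.
\end{proof}

\end{document}
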